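\documentclass[11pt]{article}
\usepackage{fullpage,amsthm,amssymb,amsmath}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\codim}{codim}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title{One giant group: the torsion burst in random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We add the edges of a $k$-uniform hypergraph in random order and follow the cokernel of its signed incidence matrix. We prove that the torsion burst seen in experiments occurs and contains exactly one giant group. For a bounded number of steps the torsion is exponentially large, and its maximum order over all other steps is bounded in probability. The odd parts of these groups obey Cohen--Lenstra laws at all primes simultaneously. The main tool is a universality theorem for quotients of a lattice by random relations of bounded length.
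\end{abstract}

\section{Introduction}

Fix $k\ge3$. Take a generator $g_x$ for each $x\in[n]$, and for a set $e=\{x_1<x_2<\cdots\}$ write $[e]=g_{x_1}-g_{x_2}+\cdots$. A $k$-uniform hypergraph $\cH$ on $[n]$ defines an abelian group $G(\cH)$ with one relation $[e]=0$ for each edge. This is the cokernel of the signed incidence matrix $M(\cH)$. We add the $\binom nk$ edges one at a time in uniformly random order, and study the torsion subgroup $T_m$ after $m$ steps.

Newman \cite{N} proposed this model as a counterpart of the Linial--Meshulam random complex. Kahle, Lutz, Newman and Parsons \cite{KLNP} had found by computer that the homology of that complex briefly acquires enormous torsion near the phase transition of \cite{LP}. In one of their runs of this \emph{torsion burst}, one group has order above $10^{26}$ and the others have order at most $4$. They conjectured Cohen--Lenstra laws for the largest group and for the groups before and after it. \L uczak and Peled \cite{LuP} conjectured that there is no torsion away from the transition. Newman singled out the existence and the uniqueness of the burst as the two basic problems, and observed the same phenomenon in the hypergraph process. He showed that $T_m$ is trivial asymptotically almost surely (a.a.s.) if $m/n\to\infty$ or $m/n\to0$. The burst occurs in the linear range between these.

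In that range the rank over a fixed field is well understood \cite{PS,CFP,ACGM,CEGHR,CR}. The threshold for dependence of the columns is $m\sim c^*n$, where
\[
k=\frac{\lambda(e^\lambda-1)}{e^\lambda-1-\lambda},\qquad c^*=\frac{\lambda}{k(1-e^{-\lambda})^{k-1}} .
\]
Cohen--Lenstra laws are also known for some matrices of bounded degree, such as those of regular graphs \cite{Me1} and determinantal hypertrees \cite{J}. These results concern fixed primes. To show that a torsion group is small, or cyclic, one has to control exponentially many primes at once. Nguyen and Wood \cite{NW} did this for matrices with independent entries and at least $n^\epsilon$ nonzero entries per column. We do it here with $k$ entries per column, at the critical point.

For $j\ge1$ let $\mu_j$ be the Cohen--Lenstra law \cite{CL} on all finite abelian groups,
\[
\mu_j(A)=\frac1{|A|^j|\Aut A|}\prod_{i>j}\zeta(i)^{-1}.
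\]

\begin{theorem}\label{main}
Fix $k\ge3$. There are a constant $a>0$ and random steps $\tau_j=\tau_j(n)$, $j\in\Z$, such that for each fixed $J$ a.a.s.\ $\tau_{-J}<\dots<\tau_J$, and the following hold.
\begin{enumerate}
\item[(a)] \emph{Existence.} A.a.s.\ $e^{an}\le|T_m|\le k^{n/2}$ for all $\tau_0\le m<\tau_1$. Moreover $\tau_0/n\to c^*$ in probability, and $\tau_J-\tau_{-J}$ is bounded in probability.
\item[(b)] \emph{Uniqueness.} The maximum of $|T_m|$ over all steps $m\notin[\tau_0,\tau_1)$ is bounded in probability.
\item[(c)] \emph{Rise and fall.} For fixed $j$, a.a.s.\ the odd part of $T_m$ is one group $A_j$ throughout $[\tau_j,\tau_{j+1})$. If $j\ne0$, then $A_j$ converges in distribution to the odd part of a group with law $\mu_{|j|}$. The probability that odd torsion occurs at some step outside $[\tau_{-J},\tau_J)$ tends to $0$ as $n\to\infty$ and then $J\to\infty$.
\item[(d)] \emph{The giant.} The Sylow subgroups of $A_0$ at odd primes $q$ converge jointly to independent groups, taking the value $A$ with probability $|\Aut A|^{-1}\prod_{i\ge1}(1-q^{-i})$. Furthermore
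\[
\Pr(A_0\text{ is cyclic})\longrightarrow\prod_{q\text{ odd prime}}\Big(1+\frac1{q^2-q}\Big)\prod_{i\ge2}(1-q^{-i})=0.9775\ldots
\]
\end{enumerate}
\end{theorem}

Thus the giant appears in a single step and disappears in a single step. Its odd part follows the law predicted for class groups of imaginary quadratic fields, and its two neighbours follow the law predicted for real quadratic fields. The steps $\tau_j$ are those at which a certain rank drops, so consecutive groups $A_j$ may coincide; in \cite{KLNP} only distinct groups are counted.

Theorem \ref{main} rests on a result that does not mention hypergraphs. Let $\Lambda\cong\Z^u$ be a lattice. Let $U_0,\dots,U_L$ be independent random elements of $\Lambda$, with $U_1,\dots,U_L$ identically distributed, and let the $U_i'$ be independent copies. We call
\[
X=\sum_{i=0}^L(U_i-U_i')
\]
a \emph{relation of length $L$}, with \emph{step} $\xi=U_1-U_1'$. It is \emph{admissible}, for a size $s$ and constants $\delta,K,C$, if:
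\begin{enumerate}
\item[(A1)] $\Pr(\xi\in\Lambda')\le1-\delta$ for every proper subgroup $\Lambda'$;
\item[(A2)] $\Pr(\xi\in F)^k\le K(\dim F+1)/s$ for every prime $q$ and every subspace $F$ of $\Lambda/q\Lambda$;
\item[(A3)] every atom of every $U_i$ has probability at least $s^{-C}$, and the quotient of $\Lambda$ by any set of atoms of $X$ has torsion of order at most $e^{Cs}$.
\end{enumerate}
No independence between coordinates is assumed. We write $T(G)$ for the torsion subgroup of $G$.

\begin{theorem}\label{lattice}
There is $L_0=L_0(k,\delta,K)$ with the following property. Fix $L\ge L_0$ and $C$, and let $s\to\infty$. Let $X_1,\dots,X_s$ be independent copies of an admissible relation of length $L$, and put $Q=\Lambda/\langle X_1,\dots,X_s\rangle$. The following hold uniformly over all admissible relations.
\begin{enumerate}
\item[(a)] A.a.s.\ $X_1,\dots,X_s$ have rank $\min(s,u)$.
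\item[(b)] If $u=s$, then a.a.s.\ $|Q|\ge2^{s/4}$.
\item[(c)] Let $u=s-j$ with $j$ fixed, and fix $P\ge2$. With probability at least $1-20/P-o(1)$, the Sylow subgroups of $T(Q)$ at the primes $q>P$ are all trivial if $j\ne0$, and all cyclic if $j=0$.
\item[(d)] With $j,P$ as in (c), let $A$ be a finite abelian group whose order has no prime factor above $P$. As $s\to\infty$ and then $L\to\infty$, the probability that the part of $T(Q)$ at the primes $q\le P$ is isomorphic to $A$ tends to
\[
\frac1{|A|^{|j|}|\Aut A|}\prod_{q\le P}\prod_{i>|j|}(1-q^{-i}).
\]
\end{enumerate}
\end{theorem}

\section{Outline of the proof of Theorem \ref{main}}

We work in continuous time. Each $k$-set arrives according to a Poisson process of rate $n/\binom nk$, and $\cH_t$ consists of the arrivals up to time $t$. Repeated arrivals do not change the group, and a.a.s.\ there are none at bounded times. Put $G_t=G(\cH_t)$. Dependence and nullity of a set of edges refer to the corresponding columns of $M$. If the columns of an integer matrix with $n$ rows have norm at most $b\ge1$, then all its minors and the order of the torsion of its cokernel are at most $b^n$ \cite{So}. We call this Hadamard's bound.

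Let $C_t$ be the vertex set of the $2$-core of $\cH_t$. We use the following facts \cite{Mo,CW}, valid for $t$ in a neighbourhood of $[c^*,\infty)$. The numbers of vertices and edges of the core, divided by $n$, converge in probability to positive continuous functions of $t$. The first tends to $1$ as $t\to\infty$. The two agree at $c^*$, which is less than $1$, and the second is larger for $t>c^*$. Given its degrees, the core is uniformly distributed. At $c^*$ its degree distribution converges to the Poisson law with parameter $\lambda$ conditioned to be at least $2$, which has mean $k$.

For $D\subseteq[n]$, let $\Gamma_t\le G_t$ be generated by the differences $g_x-g_y$ with $x,y\in D$. We will take $D$ to be nearly the whole core. The first key statement is that little torsion lies outside $\Gamma_t$.

\begin{proposition}\label{outside}
There are $\epsilon_0,\delta_0>0$ such that the following holds for fixed $t_0\ge c^*-\epsilon_0$. A.a.s.\ $T(G_t/\Gamma_t)$ is a $2$-group for all $t\ge t_0$ and all $D\subseteq C_{t_0}$ with $|C_{t_0}\setminus D|\le\delta_0n$. The largest order of these groups is bounded in probability, with a bound independent of $t_0$.
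\end{proposition}

The second puts $\Gamma_t$ into the setting of Theorem \ref{lattice}. A path of edges joined at vertices of degree two acts as one long relation. We set aside linearly many such paths and reveal everything else first, including the future of the process.

\begin{proposition}\label{structure}
There are $\delta,K>0$, depending only on $k$, such that the following holds for every large $L$ and every $\eta>0$ that is small in terms of $L$. Put $t_\pm=c^*\pm\eta$. There is a $\sigma$-algebra $\mathcal F$ that determines a set $D$, an integer $s=\Theta(n)$ and groups $\Lambda_t$, $t_-\le t\le t_+$, each a quotient of the earlier ones, such that a.a.s.:
\begin{enumerate}
\item[(i)] $D\subseteq C_{t_-}$ and $|C_{t_-}\setminus D|\le\delta_0n$.
\item[(ii)] Every $\Lambda_t$ is a lattice and $\Gamma_t=\Lambda_t/\langle X_1,\dots,X_s\rangle$. Given $\mathcal F$, the $X_i$ are independent copies of a relation of length $L$ that is admissible in every $\Lambda_t$, with constants $\delta$, $K$ and $C=C(k,L,\eta)$.
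\item[(iii)] The rational nullity of $\cH_t$ equals that of $X_1,\dots,X_s$ in $\Lambda_t$.
\item[(iv)] The rank $u(t)$ of $\Lambda_t$ drops by at most one at each arrival, and both $u(t_-)-s$ and $s-u(t_+)$ are $\Omega(n)$.
\end{enumerate}
For fixed $J$, the number of edges arriving while $|u(t)-s|\le J$ is bounded in probability, with a bound independent of $L$ and $\eta$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tau_j$ be the step at which $u(t)$ first equals $s-j$. A surjection between lattices of equal rank is an isomorphism, so $\Gamma_t$ is a fixed group $\Gamma^{(j)}$ during $[\tau_j,\tau_{j+1})$. Given $\mathcal F$, Theorem \ref{lattice} applies to $\Gamma^{(j)}$. The sequence
\[
0\to T(\Gamma_t)\to T(G_t)\to T(G_t/\Gamma_t)
\]
is exact. By Proposition \ref{outside}, $T(G_t)$ and $T(\Gamma_t)$ therefore have the same odd part for all $t\ge t_-$, and the supremum of the ratio of their orders is bounded in probability.

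By Theorem \ref{lattice}(a) and (iii), a.a.s.\ the first $\tau_0$ edges are rationally independent and $\Gamma^{(0)}$ is finite. The first fact shows that $T_m$ embeds in $T_{m'}$ whenever $m\le m'\le\tau_0$. The second shows that, for $j\ge0$, the group $\Gamma_t$ is a quotient of the finite group $\Gamma^{(j)}$ at all times after $\tau_j$.

Now let $L\to\infty$ and $\eta\to0$ sufficiently slowly with $n$. By Theorem \ref{lattice}(c,d), $T(\Gamma^{(j)})$ converges in distribution to $\mu_{|j|}$ for $j\ne0$. The cases $j=\pm1$ give (b). Since $\mu_J(0)\to1$ as $J\to\infty$, we also get (c). The case $j=0$ gives (d), because the factor indexed by $q$ is the Cohen--Lenstra probability that a $q$-group is cyclic.

The assertions about times in (a) follow from Proposition \ref{structure}, and the upper bound is Hadamard's. For the lower bound, run the argument with one fixed $L$. By Theorem \ref{lattice}(b), a.a.s.\ some $T_m$ has order at least $e^{2an}$, for a constant $a>0$. By (b) this $m$ lies in $[\tau_0,\tau_1)$, and the orders in that interval agree up to a factor bounded in probability.
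\end{proof}

\section{Solutions with small support}

A \emph{solution} is a homomorphism $G_t\to\R/\Z$, regarded as a function on the vertices. For $R\subseteq[n]$ put $G_t[R]=G_t/\langle g_x:x\notin R\rangle$. Its characters are the solutions supported in $R$. We begin by sharpening the count of small cocycles in \cite{N}.

\begin{definition}
A set $S$ is a \emph{cluster} with roots $S_0\subseteq S$ if two conditions hold. The vertices $x\in S\setminus S_0$ can be assigned distinct edges $e_x\ni x$, each with at least two vertices in $S$. No edge meets $S$ in a single vertex, unless that vertex is a root.
\end{definition}

\begin{lemma}\label{clusters}
There are $\epsilon_0,\delta_1>0$ and $\theta<1$ such that, for $0\le j<i\le\delta_1n$ and $t_0\ge c^*-\epsilon_0$, the expected number of pairs $(S,S_0)$ of sizes $i,j$ that form a cluster at some time $t\ge t_0$ is at most $\omega(t_0)\binom nje^j\theta^{i-j}$. Here $\omega$ is bounded and tends to $0$ at infinity.
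\end{lemma}

\begin{proof}
Consider times in $[t,t+\epsilon_0]$. For a non-root $x$, the expected number of edges of $\cH_{t+\epsilon_0}$ containing $x$ and another vertex of $S$ is at most $(t+\epsilon_0)k(k-1)i/n$. Independently, $\cH_t$ has no edge meeting $S$ only in $x$ with probability at most $e^{-tk(1-k\delta_1)}$. There are at most $\binom njn^{i-j}/(i-j)!$ pairs, and $i^{i-j}/(i-j)!\le e^i$. So the expectation is at most $\binom nje^j\theta(t)^{i-j}$, where
\[
\theta(t)=e\,k(k-1)(t+\epsilon_0)\,e^{-tk(1-k\delta_1)}.
\]
For $d=kc^*$ we have $(k-1)de^{1-d}<0.96$. Indeed $d=2.7538\ldots$ for $k=3$. For $k\ge4$, the identity $k=\lambda+\lambda^2/(e^\lambda-1-\lambda)$ gives $d>\lambda>k-\frac12$, which suffices. Hence for small $\epsilon_0,\delta_1$ the function $\theta(t)$ is at most $0.97$ on $[c^*-\epsilon_0,\infty)$ and decays exponentially. Sum over a grid of mesh $\epsilon_0$.
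\end{proof}

\begin{lemma}\label{reduce}
For every $R$ there is a rootless cluster $S\subseteq R$, possibly empty, such that $G_t[S]$ is finite and $T(G_t[R])\to G_t[S]$ is injective. If $g_x\ne0$ in $G_t[R]$, then $x$ lies in a cluster inside $R$ that has at most one root and that no edge meets exactly once.
\end{lemma}

\begin{proof}
Repeatedly delete from $R$ a vertex whose generator is zero or has infinite order in the current group. Each deletion is injective on torsion. For the final set $S$ the group is finite, and no edge meets $S$ exactly once. The rows of $M$ indexed by $S$ are independent, so a nonzero maximal minor supplies the edges $e_x$. This also proves the second statement when $g_x$ has finite order.

If $g_x$ has infinite order, take a rational solution supported in $R$ and nonzero at $x$, with minimal support $S$. No edge meets $S$ exactly once, and the rows indexed by $S\setminus\{x\}$ are independent. So $S$ is a cluster with root $x$.
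\end{proof}

The next lemma says that a small part of the core influences only a small part of the rest. For single vertices, compare \cite{AM}.

\begin{lemma}\label{influence}
There is $\delta_0>0$ such that for each fixed $t_1$, a.a.s.\ the following holds for all $t\in[c^*-\epsilon_0,t_1]$ and $S_0\subseteq C_t$ with $|S_0|\le4\delta_0n$. There is $R\supseteq S_0$ with $|R|\le\delta_1n$ such that $G_t/\langle g_x:x\in C_t\setminus S_0\rangle$ is the direct sum of $G_t[R]$ and a free group, compatibly with the generators indexed by $S_0$.
\end{lemma}

\begin{proof}
Reach the core by deleting vertices of degree at most one, one at a time. A deleted vertex either takes an edge with it, its \emph{own edge}, or is \emph{free}. Own edges eliminate their vertices, so $G_t$ is the direct sum of the group of the core and the free group on the free vertices. For any set $S_0$, let $R(S_0)$ be the smallest superset of $S_0$ that contains $y$ whenever it meets the own edge of $y$. For $S_0\subseteq C_t$, killing the free vertices and $C_t\setminus S_0$ kills every generator outside $R(S_0)$, by reverse induction along the deletion order. This gives the decomposition with $R=R(S_0)$.

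Every edge through a deleted vertex is the own edge of some vertex. Hence $R(S_0)$ is always a cluster with roots $S_0$. By Lemma \ref{clusters} there is a constant $C'$ such that a.a.s.\ every cluster with $j\ge1$ roots has size at most $C'j\log(en/j)$ or more than $\delta_1n$. Also, a.a.s.\ all degrees are at most $\log n$. The set $R(\{x\})$ is the union of $\{x\}$ and at most $\log n$ sets $R(\{y\})$ with $y$ deleted before $x$. By induction it cannot cross the gap, so it has size $O(\log n)$. Now add the roots one at a time. The size never crosses the gap while $C'j\log(en/j)\le\delta_1n/2$, and this determines $\delta_0$.
\end{proof}

Decrease $\delta_0$ so that $2\delta_0\le\delta_1$, and so that a.a.s.\ no $4\delta_0n$ vertices meet all edges of the core at time $c^*-\epsilon_0$. Let $D(\cH_t)$ be the set of $x\in C_t$ such that $g_x=0$ in $G_t[R]$ whenever $|R|\le\delta_1n$.

\begin{lemma}\label{rigid}
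For fixed $t\ge c^*-\epsilon_0$, a.a.s.\ $D=D(\cH_t)$ omits only $o(n)$ vertices of $C_t$. Every solution that is nonzero on at most $4\delta_0n$ core vertices vanishes on $D$. Every solution that is constant on all but $2\delta_0n$ vertices of $D$ is constant on $D$.
\end{lemma}

\begin{proof}
A vertex $x\in C_t\setminus D$ lies in a cluster $S$ as in Lemma \ref{reduce}, of size at most $\delta_1n$. By Lemma \ref{clusters}, those of size more than $b$ cover $O(nb\theta^b)$ vertices in expectation. Suppose $|S|\le b$. Each vertex of $S\cap C_t$ lies in two core edges, and each of these contains another vertex of $S\cap C_t$. So in the incidence graph $x$ is within distance $2b$ of a cycle of length at most $2b$. For fixed $b$ this holds for $O(1)$ vertices in expectation. This proves the first statement.

The second follows from Lemma \ref{influence}. For the third, if $k$ is even we may subtract the constant, since constants are solutions. If $k$ is odd the level set contains an edge, so the constant is zero. In both cases the second statement applies.
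\end{proof}

\begin{proof}[Proof of Proposition \ref{outside}]
Put $\bar G_t=G_t/\langle g_x:x\in D\rangle$. If $k$ is odd, an edge inside $D$ shows that $G_t/\Gamma_t=\bar G_t$. If $k$ is even, the map sending every $g_x$ to $1$ shows that $G_t/\Gamma_t\cong\Z\oplus\bar G_t$. So it suffices to study $T(\bar G_t)$.

Choose $t_0<t_1<\dots<t_r$ so that a.a.s.\ consecutive cores differ by at most $\delta_0n$ vertices and $|[n]\setminus C_{t_r}|\le\delta_0n$. By Lemma \ref{rigid} and induction on $i$, the generators indexed by $D(\cH_{t_i})$ vanish in $\bar G_{t_i}$. Thus for every $t\ge t_0$ we have $T(\bar G_t)=T(G_t[R])$ for some $R$ with $|R|\le\delta_1n$. This follows from Lemma \ref{influence} for $t\le t_r$ and is immediate for $t\ge t_r$. By Lemma \ref{reduce}, $T(\bar G_t)$ embeds in a finite group $G_t[S]$, where $S$ is a rootless cluster of size at most $\delta_1n$.

By Lemma \ref{clusters}, with probability tending to $1$ as $b\to\infty$, all such nonempty clusters have size at most $b$ and occur before time $b$. A.a.s.\ the incidence graph of $\cH_b$ has no connected subgraph of bounded size with two cycles. A bipartite graph with at most one cycle has at most two perfect matchings. So the nonzero minors of $M$ in the rows $S$ are, up to sign, powers of $2$ not exceeding $2^b$. The order of $G_t[S]$ divides one of them.
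\end{proof}

\section{Ranks near the threshold}

Write $e(Z)$ for the number of edges inside $Z$. There is $\delta_2>0$ such that a.a.s.
\begin{equation}\label{sparse}
\text{every subhypergraph of $\cH_2$ of minimum degree $\ge2$ has at least $\delta_2n$ edges and $\delta_2n$ vertices.}
\end{equation}
Indeed, the expected number of sets of $j$ edges on at most $kj/2$ vertices is $O(j/n)^{(k/2-1)j}$, and a small linear set of vertices meets only a small linear number of edges.

We need a rank formula that holds for all subhypergraphs and all fields at once. The idea of first pinning a bounded number of variables comes from \cite{ACGM,CEGHR}.

\begin{lemma}\label{rank}
For every $\kappa>0$, a.a.s.\ every subhypergraph of $\cH_2$ has nullity at most $\max_Z(e(Z)-|Z|)+\kappa n$ over every field, where $e(Z)$ is counted in the subhypergraph.
\end{lemma}

\begin{proof}
Fix a small $\beta>0$ and work in the cokernel of the subhypergraph $E$ over the field. Start with $F=0$. As long as adjoining some $k-1$ generators to $F$ brings more than $\beta n$ new generators into $F$, adjoin them. At the end $\dim F\le k/\beta$. Put $Z=\{x:g_x\in F\}$. Among the edges of $E$ not inside $Z$, choose a maximal set that is independent modulo the coordinates in $Z$, and let $I$ consist of the others. Counting dimensions shows that the nullity of $E$ is
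\[
e(Z)-|Z|+|I|+\dim F.
\]

It remains to exclude $|I|\ge\kappa n/2$. Condition on the number of edges of $\cH_2$, which is a.a.s.\ at most $3n$; the edges are then independent and uniform. Fix the field, the set $Z$, and the index sets of $E$ and $I$. Expose $E\setminus I$. This determines the span of $E$ and $Z$, and hence whether the stopping condition holds. An edge of $I$ lies in that span and has a vertex outside $Z$. The generator of this vertex is spanned modulo $F$ by the other $k-1$. Under the stopping condition this has probability at most $2k\beta$. By Hadamard's bound, primes above $k^{n/2}$ behave like $\Q$. The union bound is therefore $k^{n/2}2^n3^{3n}(2k\beta)^{\kappa n/2}$, which is $o(1)$ for small $\beta$.
\end{proof}

Next we show that at the threshold no intermediate part of the core is nearly as dense as the whole.

\begin{lemma}\label{balance}
In $\cH_{c^*}$, a.a.s.\ $\max_Z(e(Z)-|Z|)=o(n)$. For every $\alpha>0$ there is $\kappa>0$ such that a.a.s.\ every $Z$ with $e(Z)\ge|Z|-\kappa n$ satisfies $|Z\cap C_{c^*}|\le\alpha n$ or $|C_{c^*}\setminus Z|\le\alpha n$.
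\end{lemma}

\begin{proof}
Intersecting $Z$ with the core does not decrease $e(Z)-|Z|$. So we work inside the core, which has $N$ edges and $N+o(n)$ vertices, and we may use the configuration model. Put $\partial Z=\sum_{x\in Z}\deg x-k\,e(Z)$.

First, there is $\kappa'>0$ such that a.a.s.\ $\partial Z\ge\kappa'n$ whenever $Z$ and its complement both have more than $\alpha n$ vertices. Let $y$ be the fraction of half-edges in $Z$, which is bounded away from $0$ and $1$, and let $H$ be the binary entropy. Since $y^{d/2}+(1-y)^{d/2}\le1$ for $d\ge2$, there are at most $e^{kNH(y)/2}$ sets $Z$ with a given $y$. Suppose $\partial Z<\kappa'n$. Up to factors $e^{\epsilon n}$, where $\epsilon\to0$ with $\kappa'$, there are $e^{NH(y)}$ choices for the edges inside $Z$, and they all lie inside $Z$ with probability $e^{-kNH(y)}$. The product is exponentially small because $k\ge3$.

Now shrink each edge independently, with probability $\beta$, to a uniformly chosen one of its vertices. For a given $Z$ this raises $e(Z)$ by $\beta\,\partial Z/k+o(n)$. Let $f$ be the generating function of the limiting degree law of the core. The new incidence graph converges locally to a two-type unimodular Galton--Watson tree. Its degree generating functions are $\varphi(z)=f(1-p+pz)$ for vertices, where $p=1-\beta(k-1)/k$, and $\psi(z)=(1-\beta)z^k+\beta z$ for edges. By the formula of Bordenave, Lelarge and Salez \cite{BLS}, the fraction of vertices missed by a maximum matching converges to the maximum over $y\in[0,1]$ of
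\[
\varphi\Big(1-\frac{\psi'(y)}{\psi'(1)}\Big)-\frac{\varphi'(1)}{\psi'(1)}\big(1-\psi(y)-(1-y)\psi'(y)\big).
\]
In our case this function is
\[
\Phi_\beta(y)=f\big(1-(1-\beta)y^{k-1}-\beta/k\big)-(1-\beta)\big(1-ky^{k-1}+(k-1)y^k\big).
\]
The fraction of unmatched edges has the same limit. Hence a.a.s., for all $Z$,
\begin{equation}\label{perturb}
e(Z)-|Z|+\beta\,\partial Z/k\le N\max\Phi_\beta+o(n).
\end{equation}
(It suffices to apply the shrinking to the worst $Z$.)

Since $f(0)=f'(0)=0$ and $f'(1)=k$, both $\Phi_\beta$ and $\partial\Phi_\beta/\partial\beta$ vanish at $y=0$ and $y=1$ when $\beta=0$. The derivative $\Phi_0'(y)$ has the sign of
\[
\frac{1-e^{-\lambda y^{k-1}}}{1-e^{-\lambda}}-y .
\]
This function is negative near $0$, vanishes at $0$ and $1$, and has at most one inflection point. So it has at most one zero in $(0,1)$, and therefore $\Phi_0<0$ on $(0,1)$. It follows that $\max\Phi_0=0$ and $\max\Phi_\beta=o(\beta)$ as $\beta\to0$. Taking $\beta=0$ in \eqref{perturb} proves the first assertion. Taking $\beta$ small in terms of $\kappa'$ proves the second.
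\end{proof}

\section{Long relations}

Here we prove Proposition \ref{structure}. Choose $\gamma<1/20$ with $2H(\gamma)<\delta_2/100$. Given $L$, choose $\alpha$ small in terms of $k,L,\gamma,\delta_0,\delta_2$, and take $\kappa$ from Lemma \ref{balance}. Then choose $\epsilon$ small in terms of all of these, and finally $\eta$ small.

Let $B$ consist of the last $\lfloor\epsilon n\rfloor$ vertices, and let $\cH^0_t$ be the part of $\cH_t$ avoiding $B$. This is a copy of our process on fewer vertices, run at speed $(1-\epsilon)^{k-1}+o(1)$. Put $D=D(\cH^0_{t_-})$. Then (i) holds by Lemma \ref{rigid} and the continuity of the size of the core.

A \emph{chain} consists of \emph{inner vertices} $b_0<b_1>b_2<\dots>b_{2L}$ in $B$ and $2L+2$ edges whose intersections with $B$ are
\[
\{b_0\},\ \{b_0,b_1\},\ \dots,\ \{b_{2L-1},b_{2L}\},\ \{b_{2L}\}.
\]
We require that these edges arrive by time $t_-$, and that no other edge of $\cH_{t_+}$ contains an inner vertex. Their vertices outside $B$ are the \emph{leaves} of the chain. Given the intersections of all edges with $B$, the parts outside $B$ are independent uniform subsets of $[n]\setminus B$.

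The \emph{pool} consists of the chains with all leaves in $D$. By the usual second moment calculation its size is $s=(\sigma+o(1))n$, where $0<\sigma<\epsilon$ and $\sigma$ has a positive limit as $\eta\to0$. We take $\eta<\sigma/100$. Let $\mathcal F$ record the whole process except for the leaves of the chains in the pool.

An edge $z\cup\{b\}$ of a chain says that $g_b=(-1)^k[z]$. An edge $z\cup\{b<b'\}$ says that $g_{b'}-g_b=(-1)^k[z]$. Eliminating the inner vertices turns a chain in the pool into the single relation
\[
X=\sum_{i=0}^L\big([z_i]-[z_i']\big).
\]
Given $\mathcal F$, the sets $z_i,z_i'$ are independent uniform subsets of $D$, of size $k-1$ for $i=0$ and $k-2$ for $i\ge1$.

Let $\cH'_t$ be $\cH_t$ without the edges and inner vertices of the pool, and put $G'_t=G(\cH'_t)$. Let $\Lambda_t\le G'_t$ be generated by the $g_x-g_y$ with $x,y\in D$. Taking $U_i$ to be $[z_i]$ minus one of its values shows that $X$ is a relation of length $L$ in $\Lambda_t$. We have $G_t=G'_t/\langle X_1,\dots,X_s\rangle$ and $\Gamma_t=\Lambda_t/\langle X_1,\dots,X_s\rangle$.

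The main point is that removing the pool makes room for ordinary edges, in a proportion that does not depend on $L$. Let $\mathcal E$ consist of the edges that avoid $B$ and arrive in $(t_+,t_++\sigma/10]$.

\begin{lemma}\label{room}
A.a.s.\ the edges of $\cH'_{t_+}\cup\mathcal E$ are independent over every field.
\end{lemma}

\begin{proof}
Put $\cH^+=\cH_{t_+}\cup\cH^0_{t_++\sigma/5}$, and let $C^+$ be the vertex set of the core of $\cH^0_{t_++\sigma/5}$. A.a.s.\ $\cH^+$ has at most $\sigma n/4$ edges outside $\cH_{c^*}$. Its core has at most $\alpha n$ vertices outside $C_{c^*}$, and $|C^+\setminus D|\le\alpha n$. Call a set $P$ of chains \emph{large} if it consists of at least a $1-\gamma$ fraction of the chains with all leaves in $C^+$, and of no others. A.a.s.\ the pool is large, there are at most $e^{2H(\gamma)\sigma n}$ large sets, and each has at least $0.9\sigma n$ chains.

We claim that a.a.s., for every large $P$, the hypergraph $\cH^+-P$ has $e(Z)\le|Z|$ for all $Z$. Otherwise take a minimal counterexample $Z$, chosen as a function of $\cH^+-P$. It spans a subhypergraph of minimum degree at least $2$. So it lies in the core of $\cH^+$, and $|Z|\ge\delta_2n$ by \eqref{sparse}. In $\cH_{c^*}$ it spans at least $|Z|-\kappa n$ edges. Lemma \ref{balance} gives $|C_{c^*}\setminus Z|\le\alpha n$, and hence $|C^+\setminus Z|\le2\alpha n$.

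Given $\cH^+-P$, the leaf sets of the chains in $P$ are independent uniform subsets of $C^+$. The probability that half of these chains have a leaf outside $Z$ is thus at most $2^{|P|}O(L\alpha)^{|P|/2}$, which survives a union bound over $P$. So at least $0.45\sigma n$ chains of $P$ have all their leaves in $Z$. Add their inner vertices to $Z$. Each chain contributes one more edge than vertices. The new set has $e(Z)-|Z|\ge0.2\sigma n$ in $\cH_{c^*}$, contradicting Lemma \ref{balance}. This proves the claim.

By Lemma \ref{rank}, every $\cH^+-P$ has nullity $o(n)$ over every field. Each minimal dependent set is the only one that survives the deletion of some $o(n)$ edges, so over a given field there are $e^{o(n)}$ of them. By \eqref{sparse}, each contains at least $\delta_2n/2$ edges that avoid $B$.

Condition on $\cH^+$ and on the arrival times of the edges meeting $B$. This determines the large sets, while the other edges have independent uniform arrival times. Delete those that arrive in the last $\sigma/20$ units of time. For a given $P$, a rational dependency survives with probability at most $e^{-\delta_2\sigma n/50+o(n)}$. If none survives, then by Hadamard's bound what remains is dependent modulo only $O(n)$ primes. Deleting the edges of the preceding $\sigma/20$ units destroys the dependencies modulo these primes, with the same bound on failure. By the choice of $\gamma$ we may take a union bound over $P$. Now let $P$ be the pool.
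\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
By Lemma \ref{room}, every $G'_t$ is torsion-free and (iii) holds. We also obtain that a.a.s., for all $t\in[t_-,t_+]$, all primes $q$ and all $Z\subseteq D$,
\begin{equation}\label{spread}
(|Z|/n)^ks\le40k^k(r+1),\qquad r=\dim\langle g_x:x\in Z\rangle\text{ in }G'_t/qG'_t .
\end{equation}
It suffices to treat $t=t_+$. If \eqref{spread} fails, choose $q$ and $Z$ using only $\cH_{t_+}$. The number of edges of $\mathcal E$ inside $Z$ is then Poisson with mean at least $2(r+1)$, so it exceeds $r$ with probability at least $1/2$. These edges would be dependent modulo $q$ and $\cH'_{t_+}$. By Lemma \ref{room} this has probability $o(1)$.

We check admissibility. For (A1), a proper subgroup of $\Lambda_t$ is killed by a nontrivial character. Extend it to $G'_t$. We obtain a solution $v$ for $\cH^0_{t_-}$ that is not constant on $D$. By Lemma \ref{rigid}, $v$ is nonconstant on a random $(k-1)$-subset $\{x_1<\dots<x_{k-1}\}$ of $D$ with probability at least $\delta_0$. The two sets $z$ obtained by omitting $x_i$ or $x_{i+1}$ have values $v([z])$ that differ by $\pm(v(x_i)-v(x_{i+1}))$. Hence $v([z_1])$ takes no value with probability above $1-\delta_0/k$. This gives (A1) with $\delta=\delta_0/k$.

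For (A2), let $p=\Pr(\xi\in F)$. We can fix $z_1'$ and $k-3$ elements of $z_1$ so that at least $p(|D|-k)$ choices of the remaining element $x$ give $\xi\in F$. Here $\xi$ equals $\pm g_x$ plus one of $k-2$ fixed elements. So these $g_x$ span a space of dimension at most $\dim F+k$, and \eqref{spread} gives (A2) with $K=K(k)$. For (A3), a quotient of $\Lambda_t$ by atoms embeds in the corresponding quotient of $G'_t$, and Hadamard's bound applies. This proves (ii).

For (iv), note that $[e]\in\Lambda_t$ for every $k$-set $e\subseteq D$. This is clear for even $k$, and for odd $k$ it holds because $D$ contains an edge of $\cH^0_{t_-}$. A.a.s.\ $\Omega(n)$ edges inside $D$ arrive during $(t_-,c^*]$. By Lemmas \ref{rank} and \ref{balance}, $\cH_{c^*}$ has nullity $o(n)$. So these edges and $X_1,\dots,X_s$ have rank $s+\Omega(n)$ in $\Lambda_{t_-}$. At time $t=c^*+\eta/2$ the core has $\Omega(n)$ more edges than vertices, so $\cH_t$ has nullity $\Omega(n)$. By (iii) and Theorem \ref{lattice}(a), $s-u(t)=\Omega(n)$. Adding one relation lowers $u(t)$ by at most one.

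For the last assertion, reveal $\cH_{t_-}$ and the set of edges meeting $B$ that arrive by $t_+$, but no arrival times after $t_-$. This determines $D$ and the pool. As time runs, the first moment with $u(t)=s+J$ is a stopping time. Until $c^*+\eta/2$, edges arrive at total rate at most $7n$, because the at most $3\eta n$ revealed future edges have uniform arrival times. If $e\subseteq D$ has $[e]=0$ in $G'_t$, then each of its generators is spanned by the other $k-1$. By \eqref{spread} this holds for only $o(n^k)$ sets $e$. Every other $e\subseteq D$ lowers $u(t)$ when it arrives. So each arrival lowers $u(t)$ with conditional probability bounded below in terms of $k$ alone.
\end{proof}

\section{Proof of Theorem \ref{lattice}}

Put $h=\lfloor L/2\rfloor$ and $S_r=\sum_{i=1}^r(U_i-U_i')$. For a character $\chi$ of $\Lambda$ let $\phi(\chi)=\E\chi(\xi)=|\E\chi(U_1)|^2$, which lies in $[0,1]$. For a subgroup $V$ of $\Lambda$, or a subspace of $\Lambda/q\Lambda$, put
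\[
\rho(V)=\Pr(S_h\in V)=\E_{\chi\in V^\perp}\,\phi(\chi)^h .
\]
The same Fourier formula gives $\Pr(X\in V)\le\rho(V)$. By an \emph{atom} we mean an atom of $X$. These include $0$ and the atoms of $S_r$ for $r\le L$, and each has probability at least $s^{-O(1)}$. Fix a prime $q_\infty>\max(e^{Cs},2s^{50})$. By (A3), a set of atoms has the same rank modulo $q_\infty$ as over $\Q$. We extend $X_1,\dots,X_s$ to an infinite independent sequence.

The first lemma uses the swapping method of Kahn, Koml\'os and Szemer\'edi \cite{KKS}, which was applied to cokernels in \cite{Ma,NW}, together with an argument of Hal\'asz \cite{Ha}. Those papers have independent coordinates. Step 2 below replaces that assumption by (A2).

\begin{lemma}\label{swap}
Let $L$ be large in terms of $k,\delta,K$, and let $r\le2s$. With probability at least $1-\exp(-s^{1/3})$, for every prime $q$ the span $V$ of $X_1,\dots,X_r$ in $\Lambda/q\Lambda$ satisfies
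\[
\rho(V)\le2q^{-\codim V}+2s^{-50}.
\]
\end{lemma}

\begin{proof}
Put $\ell=202$ and let $b$ be an integer that is large in terms of $k$ and $K$. Call a subspace $V$ of $\Lambda/q\Lambda$ \emph{bad} if $\rho=\rho(V)>2q^{-\codim V}+s^{-50}$. Let $\pi_i$ be the proportion of $\chi\in V^\perp$ with $\phi(\chi)\ge2^{-i}$.

\emph{Step 1: a bad $V$ has $\pi_i\ge2^{bi}\rho$ for some $i\ge1$.} Put $w=2^{b+3}$ and $\Sigma=\{\chi\in V^\perp:1-\phi(\chi)\le\delta/(2w^2)\}$. The function $\sqrt{1-\phi}$ is subadditive, so $\phi\ge1-\delta/2$ on the $w$-fold sumset $w\Sigma$. By (A1), the average of $\phi$ over a nontrivial subgroup is at most $1-\delta$. Thus $w\Sigma$, which contains the identity, has trivial stabilizer. Kneser's theorem gives $|w\Sigma|\ge w(|\Sigma|-1)$. So the nontrivial characters in $\Sigma$ have proportion at most $\pi_1/w$. For $L$ large,
\[
\rho-q^{-\codim V}\le\pi_1\Big(\frac1w+\Big(1-\frac\delta{2w^2}\Big)^h\Big)+\sum_{i\ge2}2^{-(i-1)h}\pi_i\le\sum_{i\ge1}2^{-(b+2)i}\pi_i .
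\]
The left side exceeds $\rho/2$, and the claim follows. Call the least such $i$ the \emph{level} of $V$. Since $2^{bi}\le s^{50}$, the integer $m=\lfloor2^{-(i+1)k}s/(2K)\rfloor$ is at least $\sqrt s$.

\emph{Step 2: if $F\subseteq V$ is a subspace with $\dim F<m$, then $\Pr(S_\ell\in V\setminus F)\ge2^{bi/2}\rho$.} Let $\nu$ be the law of $\xi$ modulo $q$. Choose a subspace $F^+\supseteq F$ maximizing $\nu(F^+)-\dim F^+/m$. Then $\dim F^+<2m$, so $\nu(F^+)\le2^{-i-1}$ by (A2). Let $\nu'$ be the restriction of $\nu$ to the complement of $F^+$. Its Fourier transform is real and at least $\phi-2^{-i-1}$. As $\ell$ is even,
\[
\nu'^{*\ell}(V)\ge2^{-(i+1)\ell}\pi_i\ge2^{(b-2\ell)i}\rho .
\]

Push $m\nu'$ forward to the quotient by $F^+$. By maximality, it gives each set of vectors mass at most the rank of that set, and its total mass is at most $m$. By Edmonds' description of the matroid polytope \cite{Ed}, it is a convex combination of indicators of linearly independent sets $I$ with $|I|\le m$. The $\ell$th absolute moment of the Fourier transform of $1_I$ counts the solutions in $I$ of $x_1+\dots+x_{\ell/2}=x_{\ell/2+1}+\dots+x_\ell$. No element can occur exactly once in a solution, so there are at most $\ell^\ell m^{\ell/2}$. By convexity,
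\[
\nu'^{*\ell}(F^+)\le\ell^\ell m^{-\ell/2}\le s^{-50}<\rho .
\]
Subtracting this from the previous display proves the claim.

\emph{Step 3: swapping.} Let $Y_1,\dots,Y_m$ be independent copies of $S_\ell$. By Step 2 they are linearly independent elements of $V$ with probability at least $(2^{bi/2}\rho)^m$. If this happens and $X_1,\dots,X_r$ span $V$, then some $m$ of the $X$'s can be replaced by the $Y$'s without changing the span. Each replaced vector lies in $V$ with probability at most $\rho$. Therefore
\[
\Pr(X_1,\dots,X_r\text{ span }V)\le\binom{2s}m2^{-bim/2}\Pr(Y_1,\dots,Y_m,X_{m+1},\dots,X_r\text{ span }V).
\]
Since $\binom{2s}m\le(24K\,2^{2ik})^m$, the factor in front is at most $e^{-\sqrt s}$ for large $b$.

\emph{Step 4: summing over primes.} Call $(q,V)$ \emph{relevant} if $q=q_\infty$, or if the atoms lying in $V$ have rational rank greater than $\dim V$. Suppose a given list of atoms spans a relevant $V$ modulo $q\ne q_\infty$. Then the list, with at most one further atom, has smaller rank modulo $q$ than over $\Q$. By (A3) this holds for only $s^{O(1)}$ primes. Sum Step 3 over all relevant bad pairs of level $i$, and then over $i$. The probability that $X_1,\dots,X_r$ span a relevant bad subspace is at most $s^{O(1)}e^{-\sqrt s}$.

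Finally, suppose their span $V$ modulo $q$ is not relevant. Then their rational span has dimension $\dim V$ and contains every atom in $V$. So $\rho(V)$ is at most the corresponding quantity modulo $q_\infty$, which is at most $2s^{-50}$ unless $\codim V=0$.
\end{proof}

Exposing the $X_i$ one at a time, Lemma \ref{swap} with $q=q_\infty$ proves part (a), with failure probability $O(s^{-49})$. From now on $u=s-j$ with $j$ fixed. The same exposure gives, for every prime $q$ and $J\ge1$,
\begin{equation}\label{oneprime}
\Pr(X_1,\dots,X_{u-J}\text{ are dependent modulo }q)\le4q^{-J-1}+O(s^{-49}).
\end{equation}
This can be summed over $q\le s^{25}$, but not over all primes. We must show that a random vector in a lattice of rank two is unlikely to be divisible by any large prime. For points in a box this is Ekedahl's sieve \cite{Ek}, but our vector has only polynomially many values, each of which may be exponentially large. We use an interpolation determinant, in the spirit of \cite{BP,HV}.

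\begin{lemma}\label{sieve}
A.a.s.\ $X_1,\dots,X_{u-1}$ are independent modulo every prime $q>s^{25}$.
\end{lemma}

\begin{proof}
Let $V_q$ be the span of $X_1,\dots,X_{u-2}$ modulo $q$. By symmetry it suffices to show that, with probability $1-o(1/s)$, there is no $q>s^{25}$ with $X_{u-1}\in V_q$. Condition on $X_1,\dots,X_{u-2}$. Outside an event of probability $O(s^{-49})$, they are rationally independent, and the conclusion of Lemma \ref{swap} holds for them together with any one further atom. In particular $\rho(V_q)\le4s^{-50}$ for all $q>s^{25}$.

By (A1) we can complete them to a rational basis with atoms $y_1,y_2$. Let $\Delta_0$ be its determinant. It has $O(s)$ prime factors, and those above $s^{25}$ contribute probability $O(s^{-49})$. Call the other primes above $s^{25}$ \emph{large}. Define $\Pi:\Lambda\to\Z^2$ by $\Pi(x)_i=\det(X_1,\dots,X_{u-2},y_i,x)$. For large $q$, the kernel of $\Pi$ modulo $q$ is $V_q$. Translate the $U_i$ so that each has $0$ as an atom, and put $W=\Pi(U_0+\dots+U_L)$. Its coordinates are at most $e^{Cs}$ in absolute value, by (A3). Call two points \emph{linked} if they are congruent modulo a large prime. Since $\Pi(X)$ is the difference of two independent copies of $W$, it is enough to show that two such copies are linked with probability $p\le s^{-3/2}$.

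Write $W=W'+W''$, where the summands are independent and each contains at least $h$ of $U_1,\dots,U_L$. Put $\varrho=2s^{-25}$. Each summand lies in any given line, or in any given residue class modulo a large prime, with probability at most $\varrho$. Indeed, the square of this probability is at most $\rho(V)$, where $V$ is the corresponding subgroup. For a line, the atoms in $V$ lie in the rational span of $X_1,\dots,X_{u-2}$ and one more atom, so Lemma \ref{swap} applies with $q_\infty$.

Next, $W$ lies on any given plane curve of degree $d$ with probability at most $2d\sqrt\varrho$. It suffices to treat a curve $\mathcal C$ that is irreducible over $\mathbb C$ and is not a line. Distinct translates of $\mathcal C$ meet in at most $d^2$ points, by B\'ezout's theorem. With $W'''$ an independent copy of $W''$, Cauchy--Schwarz gives
\[
\Pr(W\in\mathcal C)^2\le\Pr(W'+W''\in\mathcal C,\ W'+W'''\in\mathcal C)\le\varrho+d^2\varrho .
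\]

Take $d=s^3$ and $N=\binom{d+2}2$, and let $W_1,\dots,W_N$ be independent copies of $W$. Let $\Delta$ be the determinant of the matrix that evaluates all monomials of degree at most $d$ at these points. Any fewer than $N$ points lie on a curve of degree at most $d$, and a point off that curve gives a row outside the span of their rows. So $\Pr(\Delta=0)\le2Nd\sqrt\varrho=o(1)$. Two distinct points are congruent modulo only $O(s)$ primes. Hence the probability that three distinct points among the $W_i$ are congruent modulo one large prime is $O(N^3s\varrho)=o(1)$.

Outside these two events, the pairs that are congruent modulo a given large prime $q$ are disjoint, and each contributes a factor $q$ to $\Delta\ne0$. The number of linked pairs is thus a.a.s.\ at most
\[
\log_2|\Delta|=O(Nds)=O(Ns^4).
\]
On the other hand, this number has mean $p\binom N2$ and variance $O(pN^3)$. If $p>s^{-3/2}$, Chebyshev's inequality shows that it is a.a.s.\ $\Omega(Ns^{9/2})$, a contradiction.
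\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
Part (a) was proved above.

(c) By \eqref{oneprime} and Lemma \ref{sieve}, with probability at least $1-4/P-o(1)$ the vectors $X_1,\dots,X_{u-1}$ are independent modulo every prime $q>P$. This settles $j\le0$. For $j>0$ we show that $X_u$ and $X_{u+1}$ do not both lie in the resulting hyperplane modulo $q$. For $P<q\le s^{25}$, Lemma \ref{swap} bounds the probability that they do by $16/q^2$. A larger $q$ for which $X_u$ lies in the hyperplane divides $\det(X_1,\dots,X_u)$, which is a.a.s.\ nonzero. There are $O(s)$ such primes, and for each of them $X_{u+1}$ lies in the hyperplane with probability $O(s^{-25})$.

(d) Fix $J>|j|$ and put $N=|A|\prod_{q\le P}q$. By \eqref{oneprime} and Lemma \ref{sieve}, $\Lambda/\langle X_1,\dots,X_{u-J}\rangle\cong\Z^J$ with probability $1-O(2^{-J})-o(1)$. By (A1), every nontrivial character of order dividing $N$ has $\phi\le1-\delta/N^2$. So each of the remaining $J+j$ relations is within total variation distance $N^J(1-\delta/N^2)^L$ of the uniform law on $(\Z/N\Z)^J$. As $L\to\infty$, the law of $Q/NQ$ therefore approaches that of the cokernel of a uniform $J\times(J+j)$ matrix over $\Z/N\Z$, up to an error $O(2^{-J})$.

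By (a), the event in question a.a.s.\ coincides with $Q/NQ\cong A\oplus(\Z/N\Z)^{\max(-j,0)}$. For the uniform matrix, the probability of this event tends to the stated value as $J\to\infty$. This is the classical Cohen--Lenstra law for random matrices \cite{FW,W}, applied to the transpose when $j<0$.

(b) Put $r=\lfloor L/6\rfloor$. For a linear form $v:\Lambda\to\Z$ and $t\in\R$, write $\phi(t)=\E\cos(tv(\xi))\in[0,1]$. If $\phi(t)\ge7/8$, then $\phi(2t)\ge1-4(1-\phi(t))\ge\phi(t)^6$. Otherwise $\phi(t)^L\le\phi(t)^r/2$. In either case
\[
\phi(t)^L\le\tfrac12\phi(t)^r+\tfrac12\phi(2t)^r .
\]
The right side is the characteristic function of $v(\beta S_r)$, where $\beta$ is independent and uniform in $\{1,2\}$. The function $f(x)=\exp(-x^2/2^{s/2})$ is an average of functions $\cos(tx)$, and the determinant is linear in each column. So replacing the $X_i$ one at a time by independent copies $\beta_iY_i$ of $\beta S_r$ gives
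\[
\E f\big(\det(X_1,\dots,X_s)\big)\le\E f\big(\beta_1\cdots\beta_s\det(Y_1,\dots,Y_s)\big).
\]
After increasing $L_0$, part (a) applies to $S_r$. The last determinant is then a.a.s.\ a nonzero integer, and a.a.s.\ $\beta_1\cdots\beta_s\ge2^{s/3}$. So the right side is $o(1)$. Since $f(x)\ge1/e$ for $|x|\le2^{s/4}$, the claim follows.
\end{proof}

\section{Concluding remarks}

Theorem \ref{main} leaves two quantities undetermined. One is the exponential growth rate of the giant. The other is the law of the $2$-parts: we bound the contribution of the short cycles in Proposition \ref{outside} but do not compute it. Short cycles are known to disturb the Cohen--Lenstra law at $2$ for determinantal hypertrees \cite{Me2}.

We expect that the burst in the Linial--Meshulam process also contains exactly one giant group, but we have not proved this. For $2$-complexes the natural long relations are boundaries of triangulated polygons. These are closed walks, whose steps are not independent, so Theorem \ref{lattice} would have to be extended to cover them.

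\end{document}
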